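\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{Mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Harmonic measure on self-conformal sets]{Harmonic measure and Hausdorff measure on self-conformal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
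We prove that the harmonic measure of a non-polar self-conformal set $J\subset\R^n$, $n\ge2$, has dimension strictly smaller than that of $J$, unless a relatively open piece of $J$ is a real-analytic hypersurface. In the plane this settles Volberg's conjecture on conformal Cantor repellers. The theorem also covers self-similar sets with the open set condition and limit sets of convex cocompact Kleinian groups, in every dimension. The method extends Zdunik's theorem on polynomial Julia sets to attracting basins of arbitrary rational maps.

A compactness argument turns equality of the two dimensions into an exact free boundary condition. The dynamics then produces many harmonic functions vanishing on $J$, and we show that there is no room for all of them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper belongs to the line of work that asks when the harmonic measure of a domain agrees with the Hausdorff measure of its boundary, and what such an agreement says about the boundary.

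In codimension one the picture is essentially complete. F.~and M.~Riesz proved in 1916 that the two measures have the same null sets on a rectifiable Jordan curve. A century later rectifiability was shown to be necessary for absolute continuity in every dimension \cite{7au}, and the scale-invariant problem for the Laplacian was solved in \cite{AHMMT}. For variable coefficients, Hofmann, Martell, Mayboroda, Toro and Zhao completed the following equivalence. Their first step is a compactness argument, which replaces an approximate hypothesis by an exact one in a limiting domain.

\begin{theorem}[\cite{HMMTZ}]\label{thm:old}
Let $\Omega\subset\R^n$, $n\ge3$, be a uniform domain with $(n-1)$-Ahlfors regular boundary, and let $L$ be a Dahlberg--Kenig--Pipher operator. The elliptic measure of $L$ is an $A_\infty$ weight with respect to $\HH^{n-1}|_{\partial\Omega}$ if and only if $\partial\Omega$ is uniformly rectifiable.
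\end{theorem}

Now let the boundary be Ahlfors regular of any dimension $s>n-2$; smaller regular sets are polar. Write $\dim\omega$ for the least Hausdorff dimension of a Borel set of full harmonic measure. On a fractal one expects the \emph{dimension drop} $\dim\omega<s$, which implies $\omega\perp\HH^s$. For large $s$ it follows from universal upper bounds for $\dim\omega$ \cite{JW,Bo}; see \cite{BJ} for recent ones. Azzam \cite{Az} proved it for all uniformly non-flat boundaries with $s\ge n-1$.

Below the threshold $s=n-1$ there is no such geometric theorem. David, Jeznach and Julia \cite{DJJ} constructed regular Cantor sets in the plane on which $\omega$ is comparable to $\HH^s$. For subsets of a hyperplane the drop holds when $n-\frac32\le s<n-1$ \cite{To}, but it can fail for smaller $s$ \cite{CJT}.

The question was first asked for fractals generated by conformal maps, following Carleson's work on Cantor sets \cite{Ca}. A \emph{conformal Cantor repeller} is a set $J=\bigcap_kf^{-k}(U)\subset\C$, where $U$ is a topological disc and $f$ maps each of finitely many (at least two) topological discs, with disjoint closures in $U$, conformally onto $U$. Volberg conjectured that
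\[
\dim\omega<\dim J\quad\text{for every conformal Cantor repeller.}
\]
This is known when $J$ lies on an analytic curve and when the branches of $f$ are affine, by work of Makarov and Volberg \cite{MV}, Volberg \cite{V1}, and Urba\'nski and Zdunik \cite{UZ}. For polynomial Julia sets it is a theorem of Zdunik \cite{Zd}. The analogue for simply connected domains is in \cite{PUZ}, and special Cantor sets in $\R^n$ are treated in \cite{Ba}. To our knowledge the general case has remained open. The obstacle, isolated in \cite{V2}, is a free boundary problem: what can be said about $J$ if two positive harmonic functions vanishing on $J$ have a real-analytic ratio there?

We prove the conjecture, in every dimension and without any topological hypothesis. Self-conformal sets are introduced in Definition \ref{def:sc}. They include attractors of conformal iterated function systems with the open set condition, hyperbolic Julia sets, and limit sets of convex cocompact Kleinian groups. Call a set \emph{smooth} if, in some ball centered on it, it is a real-analytic hypersurface.

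\begin{Mtheorem}
Let $J\subset\R^n$, $n\ge2$, be a self-conformal set of dimension $s>n-2$, and let $\Omega$ range over the components of $\R^n\setminus J$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Some harmonic measure $\omega_\Omega$ is not singular with respect to $\HH^s|_J$.
\item $\sup_\Omega\dim\omega_\Omega=s$.
\item $J$ is smooth; in particular $s=n-1$.
\end{enumerate}
\end{Mtheorem}

\begin{corollary}\label{cor}
If $s\ne n-1$, or if $J$ is totally disconnected, then $\dim\omega<\dim J$. In particular Volberg's conjecture is true.
\end{corollary}

The core of the proof is local and does not need uniform expansion. It therefore also extends Zdunik's theorem, which concerns the basin of infinity of a polynomial, to all rational maps.

\begin{theorem}\label{thm:rat}
Let $f$ be a rational map of degree at least two whose Julia set $J$ is neither a circle nor an arc of a circle. Then the harmonic measure of the immediate basin of any attracting fixed point satisfies $\dim\omega<\dim J$.
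\end{theorem}

\begin{remark}
The main idea is to use many harmonic functions at once, instead of two. Suppose that $J$ is a planar Cantor repeller outside the known cases and that $\dim\omega=s$. We find a point of $J$ near which there are functions $h$ with $h=0$ on $J$ and $\Delta h=g\,\HH^s|_J$, where the Taylor polynomial of $g$ is arbitrary. The $15$ monomials of degree at most $4$ give functions whose orders of vanishing add up to at most $40+15s$. A Steklov eigenvalue estimate shows that this sum is at least $0+1+1+\dots+7+7=56$. This is impossible for $s\le1$.
\end{remark}

\begin{remark}
Our compactness scheme follows \cite{HMMTZ}, with Bourgain's dimension estimate \cite{Bo} as input, as in \cite{Ba,Az}. Lemmas \ref{lem:linear} and \ref{lem:flat2} extend the known affine and flat planar cases, and use ideas from \cite{MV,V1,UZ}. The principle that real multipliers force flatness, used in Lemma \ref{lem:jets2}, appears in \cite{EvS}. Lemma \ref{lem:count} is a local form of the dimension counts for harmonic functions of polynomial growth in \cite{CM,Li}. We believe that its use in this problem, and the convexity argument of Lemma \ref{lem:flatn}, are new.
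\end{remark}

\section{Preliminaries}

Throughout, $n\ge2$, $s>n-2$, and
\[
\alpha=s-n+2>0,\qquad t=s-\tfrac{n-2}2.
\]
A compact set $J$ is \emph{$s$-regular} if $\HH^s(J\cap B(x,r))\approx r^s$ for $x\in J$ and $0<r<\diam J$. A \emph{conformal map} on a ball is an injective holomorphic or antiholomorphic map if $n=2$, and a M\"obius map with no pole in the ball if $n\ge3$. We write $|\phi'|$ for the norm of the differential, and $\phi^*\mu(A)=\mu(\phi(A))$. Conformal maps of a fixed ball into $B(0,1)$, with $|\phi'|\ge c_0>0$ at the center, form a compact family for locally uniform convergence with all derivatives.

\begin{defn}\label{def:sc}
An $s$-regular set $J$ is \textbf{self-conformal} if there are a ball $B_0$ with center $x_0\in J$ and a constant $c_0>0$ with the following property. For all $x\in J$ and $0<r<\diam J$ there is a conformal map $\phi:B_0\to B(x,r)$ such that
\[
|\phi'(x_0)|\ge c_0r\qquad\text{and}\qquad\phi^{-1}(J)=J\cap B_0.
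\]
\end{defn}

For a conformal iterated function system with the open set condition, the attractor is regular and the open set can be chosen to meet it \cite{PRSS}. Take $B_0$ inside that set and let $\phi$ be a composition of generators. Cantor repellers are a special case. For mixing conformal expanding repellers (see \cite{PU}) one uses inverse branches, and for convex cocompact groups one uses group elements.

\begin{defn}
A compact set $J$ with more than one point is \textbf{thick} if there are $C,\beta>0$ such that
\begin{equation}\label{eq:thick}
u(y)\le C\big(|y-x|/r\big)^\beta\sup_{B(x,r)}u,\qquad y\in B(x,r),
\end{equation}
whenever $x\in J$, $r<\diam J$, and $u\ge0$ is continuous and subharmonic in $B(x,r)$ and vanishes on $J$.
\end{defn}

Estimate \eqref{eq:thick} is a standard consequence of the capacity density condition \cite[Chapter 6]{HKM}. Thus $s$-regular sets are thick, and so are uniformly perfect planar sets, such as Julia sets \cite{MR}. A thick set has no isolated points.

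\begin{lemma}\label{lem:bound}
Let $J$ be thick, let $x,r,u$ be as in \eqref{eq:thick}, and let $0<\theta<1$. Then
\[
\sup_{B(x,\theta r)}u\le C_\theta\,r^{2-n}\,\Delta u(B(x,r)).
\]
\end{lemma}

\begin{proof}
Decreasing $r$ slightly, assume $u$ is defined near $\overline{B(x,r)}$. Let $m(\tau)$ be the mean of $u$ on $\partial B(x,\tau)$. The Poisson formula gives $\sup_{B(x,\theta r)}u\le C_\theta m(r)$. Hence, by \eqref{eq:thick}, $m(\epsilon r)\le m(r)/2$ for a fixed small $\epsilon$. Finally, $m(r)-m(\epsilon r)=c_n\int_{\epsilon r}^r\Delta u(B(x,\tau))\,\tau^{1-n}d\tau$.
\end{proof}

The next definition contains what is common to our two theorems.

\begin{defn}\label{def:system}
A \textbf{conformal system} consists of a thick set $J$, a ball $B_0$ centered on $J$ of radius less than $\diam J$, a Radon measure $\sigma$ on $B_0$ with support $J\cap B_0$, and a semigroup $\cS$ of orientation-preserving conformal maps on $B_0$, such that:
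\begin{enumerate}[label=\textup{(S\arabic*)}]
\item every $\phi\in\cS$ satisfies $\phi(B_0)\Subset B_0$, $\phi^{-1}(J)=J\cap B_0$, and $\phi^*\sigma=|\phi'|^s\sigma$;
\item every ball $B\subset B_0$ centered on $J$ contains $\phi(B_0)$ for some $\phi\in\cS$.
\end{enumerate}
A \textbf{solution with density $g$} in an open subset of $B_0$ is a continuous function $h$ with $h=0$ on $J$ and $\Delta h=g\sigma$ in the sense of distributions.
\end{defn}

A self-conformal set, with $B_0$ small, gives a conformal system: take $\sigma=\HH^s|_J$ and let $\cS$ consist of all orientation-preserving conformal maps satisfying (S1). For (S2), use $\phi\circ\phi$ with $\phi$ from Definition \ref{def:sc}.

The Kelvin transformation rule reads
\begin{equation}\label{eq:kelvin}
\Delta\big(|\phi'|^{\frac{n-2}2}\,h\circ\phi\big)=|\phi'|^{\frac{2-n}2}\,\phi^*(\Delta h).
\end{equation}
So if $h$ is a solution with density $g$ and $\phi\in\cS$, then $|\phi'|^{(n-2)/2}h\circ\phi$ is a solution with density $|\phi'|^t\,g\circ\phi$.

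A \emph{chart} is a conformal map $F$ on $B_0$; in the plane we take charts holomorphic. To work \emph{in the chart $F$} means to replace $B_0$, $J$, $\sigma$ and $\phi$ by $F(B_0)$, $F(J\cap B_0)$, $F_*(|F'|^s\sigma)$ and $F\phi F^{-1}$, keeping the letters $J,\sigma,\phi$. By \eqref{eq:kelvin}, solutions with density $g$ in the chart correspond to solutions with density $|F'|^t\,g\circ F$ in $B_0$. If $\sigma$ is Hausdorff measure, it remains so in every chart.

Each $\phi\in\cS$ has an attracting fixed point $p_\phi\in J$, and by (S2) these points are dense in $J\cap B_0$. There is a \emph{Koenigs chart} $F_\phi$ with $F_\phi(p_\phi)=0$ in which $\phi$ becomes
\[
\Lambda=\rho O,\qquad0<\rho<1,\quad O\in SO(n).
\]
For $n=2$ this is Koenigs' theorem. For $n\ge3$, send the two fixed points of the loxodromic map $\phi$ to $0$ and $\infty$. We rotate and dilate Koenigs charts freely, and we often let $m\to\infty$ along a sequence for which $O^m\to I$.

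\begin{defn}
The system is \textbf{linear} if in some Koenigs chart every $\phi\in\cS$ is a similarity. It is \textbf{flat} if some real-analytic function $f\not\equiv0$ on some ball $B\subset B_0$ centered on $J$ vanishes on $J\cap B$.
\end{defn}

If the system is not linear, then there are two Koenigs charts that do not differ by a similarity.

\begin{lemma}\label{lem:flat}
\textup{(i)} If the system is flat, then in every Koenigs chart $J$ lies in a hyperplane through $0$.

\textup{(ii)} Let $J$ be $s$-regular and suppose that, in some chart, it lies in $\R^{n-1}=\{x_n=0\}$. Let $B$ be a ball in the chart centered on $J$. If $f\in C^1(B\cap\R^{n-1})$ vanishes on $J$, then so does $\nabla f$. If $f$ is also real analytic, then $f\equiv0$. A harmonic function in $B$ that is even in $x_n$ and vanishes on $J$ is zero.
\end{lemma}

\begin{proof}
(i) Some partial derivative of $f$, possibly $f$ itself, vanishes on $J\cap B$ while its gradient does not. So near one of its points $J$ lies in a regular hypersurface, and by (S2) so does all of $J\cap B_0$. In a Koenigs chart let $V$ be the tangent hyperplane at $0$. For $x\in J$ we have $\dist(\rho^mO^mx,V)\lesssim\rho^{2m}$. Divide by $\rho^m$ and let $O^m\to I$ to get $x\in V$.

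(ii) If $\nabla f\ne0$ at a point of $J$, then near that point $J$ lies in a manifold of dimension $n-2<s$, which is impossible. Iterating gives the second statement. The third follows because the Cauchy data on $\R^{n-1}$ vanish.
\end{proof}

\section{Compactness argument}

\begin{defn}
A chart $F$ is \textbf{good} if there is a non-negative solution in $B_0$ with density $|F'|^t$, that is, with density $1$ in the chart $F$.
\end{defn}

\begin{lemma}\label{lem:compact}
Let $u_j\ge0$ be continuous in $B_0$, harmonic off $J$ and zero on $J$. If $\Delta u_j\to|F'|^t\sigma$ as distributions, then the chart $F$ is good.
\end{lemma}

\begin{proof}
The $u_j$ are subharmonic, with locally uniformly bounded Riesz measures. By Lemma \ref{lem:bound} at the center of $B_0$, they are locally uniformly bounded. By \eqref{eq:thick} and interior estimates they are locally uniformly H\"older continuous. Any subsequential limit is the required solution.
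\end{proof}

\begin{theorem}\label{thm:blow}
If $J$ is self-conformal and $\sup_\Omega\dim\omega_\Omega=s$, then there is a good chart.
\end{theorem}

\begin{proof}
Let $\mathcal D_k$ be dyadic partitions of $J$ \cite{DS}. They are nested, and each $Q\in\mathcal D_k$ has diameter at most $C2^{-k}$ and contains $J\cap B(x_Q,c2^{-k})$ for some $x_Q\in J$.

Fix $j\ge1$. We claim that for some $\omega=\omega_\Omega$ there are cubes $Q\in\mathcal D_k$, with $k$ arbitrarily large and $\omega(Q)>0$, such that
\begin{equation}\label{eq:close}
\sum_{Q'\in\mathcal D_{k+j},\ Q'\subset Q}\Big|\frac{\omega(Q')}{\omega(Q)}-\frac{\sigma(Q')}{\sigma(Q)}\Big|\le\frac1j.
\end{equation}
Suppose that, for a given $\omega$, there is no such cube with $k\ge k_0$. Probability vectors satisfy $\sum\sqrt{a_ib_i}\le1-\frac18(\sum|a_i-b_i|)^2$. With $\gamma=1-1/(8j^2)$, iteration therefore gives
\[
\sum_{Q\in\mathcal D_{k_0+lj}}\sqrt{\omega(Q)\sigma(Q)}\le C\gamma^l.
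\]
In this sum, the cubes with $\omega(Q)\le\gamma^{-l}\sigma(Q)$ have total harmonic measure at most $C\gamma^{l/2}$. The other cubes number at most $C\gamma^l2^{ljs}$. By the Borel--Cantelli lemma, $\dim\omega\le s-j^{-1}\log_2(1/\gamma)$. This cannot hold for every $\Omega$, which proves the claim.

Choose $\omega_j$ and $Q_j$ as in \eqref{eq:close}, with $Q_j$ so small that its inner ball $B(x_j,r_j)$ avoids the pole of $\omega_j$. The corresponding Green function $\cG_j$, extended by zero, is continuous in this ball, vanishes on $J$, and satisfies $\Delta\cG_j=\omega_j$ there. Take $\phi_j:B_0\to B(x_j,r_j)$ from Definition \ref{def:sc}. After passing to a subsequence, $F_j=(\phi_j-x_j)/r_j$ converges to a conformal map $F$. Set
\[
a_j=\frac{\sigma(Q_j)}{\omega_j(Q_j)},\qquad u_j=a_j\,r_j^{-t}\,|\phi_j'|^{\frac{n-2}2}\,\cG_j\circ\phi_j.
\]
By \eqref{eq:kelvin}, for $\eta\in C_c^\infty(B_0)$,
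\[
\int\eta\,d\Delta u_j=r_j^{-s}\int_{Q_j}\big(\eta\,|F_j'|^{\frac{2-n}2}\big)\circ\phi_j^{-1}\;a_j\,d\omega_j.
\]
The function in the last integral, extended by zero, is bounded by $C$ and is $C/r_j$-Lipschitz. By \eqref{eq:close}, replacing $a_j\omega_j$ by $\sigma$ changes the right side by at most $C(1/j+2^{-j})$. After this replacement it equals $\int\eta|F_j'|^td\sigma$. Thus $\Delta u_j\to|F'|^t\sigma$, and Lemma \ref{lem:compact} applies. If $F$ is antiholomorphic, use $\overline F$.
\end{proof}

\section{Limiting solutions}

\emph{In this section we fix a conformal system that has a good chart.}

If $F$ is good, then so are $S\circ F$ for every similarity $S$ and $F\circ\phi$ for every $\phi\in\cS$. By Lemma \ref{lem:compact}, a chart that is a limit of good charts is good. Along a sequence with $O^m\to I$, the charts $\rho^{-m}(F\circ\phi^m-F(p_\phi))$ converge to a similarity composed with $F_\phi$. Hence
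\begin{equation}\label{eq:koenigs}
\text{\emph{every Koenigs chart is good.}}
\end{equation}
Let $\cV$ be the real linear span of the non-negative solutions associated with good charts. Its elements are locally H\"older continuous. They belong to $W^{1,2}_{\rm loc}$ by Caccioppoli's inequality. Each comes with a real-analytic density, namely the corresponding combination of the functions $|F'|^t$.

\subsection{Dimension at least $n-1$}
The following lemma is close to \cite{Az}. We give a proof because we assume nothing about the components of the complement.

\begin{lemma}\label{lem:large}
If $J$ is self-conformal and $s\ge n-1$, then $J$ is smooth.
\end{lemma}

\begin{proof}
Let $u$ be the solution of a good chart and put $\delta=\dist(\cdot,J)$. By Lemma \ref{lem:bound} and interior estimates, $u\lesssim\delta^\alpha$ and $|\nabla u|\lesssim\delta^{\alpha-1}$ in $\frac12B_0\setminus J$.

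Suppose $s>n-1$, so that $\alpha>1$. Then $u$ is $C^1$ in $\frac12B_0$, and $w=|\nabla u|$ vanishes on $J$. Since $w$ is subharmonic off $J$, it is subharmonic. For $x\in J\cap\frac18B_0$ and small $r$, testing $\Delta u$ against a cutoff and applying Lemma \ref{lem:bound} to $w$ gives
\[
r^s\lesssim r^{n-1}\sup_{B(x,r/2)}w\lesssim r\,\Delta w(B(x,r)).
\]
Summing over $\approx r^{-s}$ disjoint balls, we get $\Delta w(\frac14B_0)\gtrsim1/r$ for all small $r$. This is absurd.

So $s=n-1$, and $u$ is Lipschitz in $\frac12B_0$. For a cutoff $\eta$ supported there, the Newtonian potential of $\eta\Delta u$ is a multiple of $\eta u$ plus the potential of a bounded compactly supported function. It is therefore Lipschitz, and $J$ is not removable for Lipschitz harmonic functions. A compact purely unrectifiable set of finite $\HH^{n-1}$ measure is removable \cite{DMa,NTV}. Hence $J$ has a rectifiable subset of positive measure.

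At almost every point $x$ of this subset the blow-ups of $\sigma$ converge to $\HH^{n-1}|_V$ for a hyperplane $V$. By regularity, $(J-x)/r\to V$ locally in the Hausdorff distance. Take $\phi_j:B_0\to B(x,r_j)$ from Definition \ref{def:sc} with $r_j\to0$, and let $F$ be a limit of $(\phi_j-x)/r_j$. Then $J\cap B_0=F^{-1}(V)$.
\end{proof}

\subsection{Linear systems}
For a linear system we work in a Koenigs chart $F$ in which $\cS$ consists of similarities. Fix a ball $B_1\subset F(B_0)$ centered at $0$, and let $\cS_1$ be the set of $S\in\cS$ that map $F(B_0)$ into $B_1$.

\begin{lemma}\label{lem:group}
Suppose $E\subset\R^n$ is closed, $E\cap B_1=J\cap B_1$, and $S(E)=E$ for all $S\in\cS_1$. Then near one of its points $J$ coincides with an affine subspace.
\end{lemma}

\begin{proof}
Move the origin to the fixed point of some $S=\rho O\in\cS_1$. Let $T(x)=Lx+T(0)$ belong to $\cS_1$. Along $O^m\to I$ we have $S^mTS^{-m}\to L$. So $L$ preserves $E$, and hence so does the translation by $T(0)$. Let $\Gamma$ be the closed group of vectors $b$ with $E+b=E$. Then $\Gamma\subset E$, because $0\in E$. By (S2) the points $T(0)$ are dense in $E\cap B_1$. Thus $J\cap B_1=\Gamma\cap B_1$. Near the origin, a closed subgroup of $\R^n$ is a linear subspace.
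\end{proof}

\begin{lemma}\label{lem:linear}
If $J$ is self-conformal and $s<n-1$, then the system is not linear.
\end{lemma}

\begin{proof}
Suppose it is linear. By \eqref{eq:koenigs} there is a solution $u$ in $B_1$ with density $1$. If the system is flat, arrange that $J\subset\R^{n-1}$ and replace $u$ by its even part in $x_n$. In that case every $S\in\cS_1$ preserves $\R^{n-1}$, which is the affine hull of $J$.

Let $S\in\cS_1$ have ratio $\rho$. Then $u-\rho^{-\alpha}u\circ S$ is harmonic in $B_1$ and vanishes on $J$. It is zero, either by non-flatness or by Lemma \ref{lem:flat}(ii). Hence $U_S=\lim_m\rho^{-m\alpha}u\circ S^m$ extends $u$ to $\R^n$; the sequence is eventually constant on each compact set. The closed set $E_S=\spt\Delta U_S$ is $S$-invariant and has dimension $s$.

For $S,T\in\cS_1$ the complement of $E_S\cup E_T$ is connected and dense, because $s<n-1$. The functions $U_S$ and $U_T$ are harmonic there and agree on $B_1$, so $U_S=U_T$. Thus $E_S$ does not depend on $S$. Lemma \ref{lem:group} now shows that $s$ is an integer, contradicting $n-2<s<n-1$.
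\end{proof}

\subsection{Non-linear systems have many solutions}
We say that $\cV$ \emph{has all $k$-jets} in a given Koenigs chart if every real polynomial of degree at most $k$ is the $k$-th Taylor polynomial at $0$ of the density of an element of $\cV$, computed in that chart.

\begin{lemma}\label{lem:jets2}
Let $n=2$ and let the system be neither linear nor flat. For every $k$ there is a Koenigs chart in which $\cV$ has all $k$-jets.
\end{lemma}

\begin{proof}
Write $\lambda_\phi=\phi'(p_\phi)$ and normalize $F_\phi'(p_\phi)=1$, so that
\begin{equation}\label{eq:kd}
\lambda_\phi^{-m}(\phi^m)'\to F_\phi'\quad\text{locally uniformly in }B_0.
\end{equation}
For charts $F,G$ let $\psi_{G,F}$ be a branch of $((G\circ F^{-1})')^{s/2}$. If $G$ is good, its solution has density $|\psi_{G,F}|^2$ in the chart $F$.

\smallskip\noindent\textbf{Step 1.} \emph{For every Koenigs chart $F$ there is a good chart $G$ such that $\psi_{G,F}$ is not a polynomial.}
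Choose $\phi\in\cS$ that is not affine in the chart $F$. The charts $F\circ\phi$ and $F_\phi$ are good. Put $P=\psi_{F\circ\phi,F}$ and $R=\psi_{F_\phi,F}$. In the chart $F$,
\[
P=(\phi')^{s/2},\qquad(R\circ\phi)\,P=cR,\quad c\ne0.
\]
Suppose $P$ and $R$ are polynomials; then $\deg P\ge1$. Continue $\phi=\int P^{2/s}$ analytically along a ray that avoids the zeros of $P$. On this ray $|\phi(z)|\approx|z|^{1+2\deg P/s}$ for large $z$. So $(R\circ\phi)P$ grows faster than $R$, a contradiction.

\smallskip\noindent\textbf{Step 2.} \emph{Non-vanishing Taylor coefficients.}
Choose $\chi_1,\chi_2\in\cS$, with fixed points $p_i$ and Koenigs charts $F_i$, such that $F_2'/F_1'$ is not constant. Let $G_i$ be given by Step 1 for $F_i$. Each derivative of $\psi_{G_i,F_i}$ has isolated zeros, and $J$ has no isolated points. So there is a disc $B\Subset B_0$ centered on $J$ such that, for $i=1,2$, the derivatives of $\psi_{G_i,F_i}$ of orders $0,\dots,k$ have no zeros in $F_i(B)$.

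Let $\gamma\in\cS$ with $\gamma(B_0)\subset B$, let $i\in\{1,2\}$, and put $\phi_m=\gamma\circ\chi_i^m$. Then $p_{\phi_m}\to\gamma(p_i)\in B$, and by \eqref{eq:kd}
\begin{equation}\label{eq:mult}
\lambda_{\phi_m}/\lambda_{\chi_i}^m\to(F_i\circ\gamma)'(p_i).
\end{equation}
Differentiating $F_{\phi_m}\circ\phi_m=\lambda_{\phi_m}F_{\phi_m}$ and using Koebe's distortion theorem, we also get
\[
\frac{F_{\phi_m}'(z)}{F_{\phi_m}'(p_i)}=\frac{(F_{\phi_m}\circ\gamma)'(\chi_i^m(z))}{(F_{\phi_m}\circ\gamma)'(p_i)}\cdot\frac{(\chi_i^m)'(z)}{\lambda_{\chi_i}^m}\to F_i'(z)
\]
locally uniformly. Thus $F_{\phi_m}\to F_i$ up to affine maps. It follows that, for large $m$, the Taylor coefficients of $\psi_{G_i,F_{\phi_m}}$ at $0$ of orders $0,\dots,k$ are all non-zero.

\smallskip\noindent\textbf{Step 3.} \emph{Let $q=2\cdot k!$. For some $\gamma$ and $i$ there are arbitrarily large $m$ for which $\lambda_{\phi_m}^q$ is not a positive real number.}
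Suppose not. Letting $m\to\infty$ in \eqref{eq:mult} along a sequence with $(\lambda_{\chi_i}/|\lambda_{\chi_i}|)^m\to1$, we get
\begin{equation}\label{eq:real}
\big[(F_i\circ\gamma)'(p_i)\big]^q>0\qquad\text{for $i=1,2$ and all $\gamma\in\cS$ with }\gamma(B_0)\subset B.
\end{equation}
Apply this with $i=2$ to $\gamma\circ\chi_1^m$, and pass to the limit in the same way. This gives $[(F_2\circ\gamma)'(p_1)\,F_1'(p_2)]^q>0$. Dividing by \eqref{eq:real} with $i=1$, we see that the non-constant holomorphic function $(F_1'(p_2)F_2'/F_1')^q$ is real at every point $\gamma(p_1)$. By (S2) these points are dense in $J\cap B$. So its imaginary part vanishes on $J\cap B$ and the system is flat, a contradiction.

\smallskip\noindent\textbf{Step 4.} We have found $\phi\in\cS$ and a good chart $G$ such that $\lambda=\lambda_\phi$ has $\lambda^q\notin(0,\infty)$, and $\psi=\psi_{G,F_\phi}=\sum\psi_az^a$ has $\psi_0,\dots,\psi_k\ne0$. In the chart $F_\phi$, the good charts $G\circ\phi^j$, $j\ge0$, give densities proportional to $|\psi(\lambda^jz)|^2$. Their Taylor polynomials are
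\[
\sum_{a+b\le k}\psi_a\overline{\psi_b}\,(\lambda^a\bar\lambda^b)^j\,z^a\bar z^b.
\]
The numbers $\lambda^a\bar\lambda^b$ with $a+b\le k$ are distinct. Indeed, a coincidence would give $(\lambda/\bar\lambda)^l=1$ for some $1\le l\le k$, and then $\lambda^q>0$. By Vandermonde's determinant, these real polynomials span all polynomials of degree at most $k$.
\end{proof}

\begin{lemma}\label{lem:jetsn}
Let $n\ge3$, let $J$ be self-conformal, and let the system be non-linear. Fix a Koenigs chart and an integer $k$. If the system is not flat, then $\cV$ has all $k$-jets. If it is flat, with $J\subset\R^{n-1}$, the same holds for the densities restricted to $\R^{n-1}$.
\end{lemma}

\begin{proof}
Put $d=n$ in the first case and $d=n-1$ in the second, and work in the given chart. Let $\Pi\subset\R^n\cup\{\infty\}=S^n$ be the set of poles of the good charts. A finite pole $p$ gives the density $|x-p|^{-2t}$, up to a constant. We have $\infty\in\Pi$ and $\phi^{-1}(\Pi)\subset\Pi$ for $\phi\in\cS$. Some $\phi$ is not a similarity, so $\Pi$ has at least two points.

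Let $Z$ be the smallest real algebraic subset of $S^n$ containing $\Pi$. M\"obius maps preserve algebraic sets, so $\phi^{-1}(Z)\subset Z$. The decreasing chain $\phi^{-j}(Z)$ stabilizes, hence $\phi(Z)=Z$. The closed set $Z$ contains a point other than the repelling fixed point of $\phi$, so it contains $p_\phi$. These points are dense in $J$, and thus $Z\supset J$.

If the lemma fails, there is a polynomial $P\ne0$ on $\R^d$, of degree at most $k$, such that $P(\partial_x)|x-p|^{-2t}=0$ at $x=0$ for all finite $p\in\Pi$. The left side equals $|p|^{-2t-2k}R(p)$ for a polynomial $R$. Then $R$ vanishes on $Z\cap\R^n$, hence on $J$. By non-flatness or Lemma \ref{lem:flat}(ii), it vanishes on $\R^d$. Therefore $P(\partial)|x|^{-2t}=0$ on $\R^d\setminus\{0\}$.

Write $P=\sum|x|^{2m}H_{l,m}$, with $H_{l,m}$ harmonic and homogeneous of degree $l$. In $\R^d$ one has $\Delta|x|^{-a}=a(a+2-d)|x|^{-a-2}$ and
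\[
H_{l,m}(\partial)|x|^{-a}=(-1)^l\,a(a+2)\cdots(a+2l-2)\,H_{l,m}(x)\,|x|^{-a-2l}.
\]
Since $2t>n-2\ge d-2$, we obtain $\sum c_{l,m}H_{l,m}|x|^{-2t-2m-2l}=0$ with all $c_{l,m}\ne0$. Different terms have different homogeneity or different spherical degree. So every $H_{l,m}$ is zero, a contradiction.
\end{proof}

\subsection{Counting solutions}

\begin{lemma}\label{lem:count}
There is $k=k(n,s)$ such that, if the system is not flat, then in no Koenigs chart does $\cV$ have all $k$-jets.
\end{lemma}

\begin{proof}
Suppose $\cV$ has all $k$-jets in a Koenigs chart. Dilate the chart so that it contains the closed unit ball, and write $B^r=B(0,r)$. Let $P_1,\dots,P_N$ be the monomials of degrees $k_i\le k$, so $N=\binom{k+n}n$. Choose $h_i\in\cV$ with density $g_i=P_i+O(|x|^{k+1})$, and form the Gram matrix
\[
M(r)=\Big(\fint_{\partial B^r}h_ih_j\Big)_{i,j},\qquad0<r\le1.
\]
Each $h_i$ vanishes on the support of each $\Delta h_j$. By mollification, $\Delta(h_ih_j)=2\nabla h_i\cdot\nabla h_j$. Hence
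\begin{equation}\label{eq:Mprime}
M'(r)=\frac2{|\partial B^r|}\Big(\int_{B^r}\nabla h_i\cdot\nabla h_j\Big)_{i,j}\ge0.
\end{equation}

\smallskip\noindent\textbf{Lower bound for $\det M$.}
The function $h_{i,m}=\rho^{-m(k_i+\alpha)}h_i\circ\Lambda^m$ is a solution with density $\rho^{-mk_i}g_i\circ\Lambda^m$. Along $O^m\to I$ these densities tend to $P_i$ uniformly on $B^1$. By non-flatness the measures $P_i\sigma$ are linearly independent in $B^1$. So there are $\eta_l\in C_c^\infty(B^1)$ with $\int\eta_lP_i\,d\sigma=\delta_{il}$. For $h=\sum c_ih_{i,m}$ we get $\int h\,\Delta\eta_l=c_l+o(1)|c|$. Since $h^2$ is subharmonic, for large $m$ in our sequence
\[
|c|^2\lesssim\int_{B^1}h^2\lesssim\fint_{\partial B^1}h^2.
\]
Thus the Gram matrix of the $h_{i,m}$ on $\partial B^1$ is bounded below, and
\begin{equation}\label{eq:lower}
\det M(\rho^m)\gtrsim\rho^{2m\sum(k_i+\alpha)}.
\end{equation}
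In particular, by \eqref{eq:Mprime}, $M(r)$ is positive definite for every $r$.

\smallskip\noindent\textbf{Upper bound for $\det M$.}
Let $Y_1,Y_2,\dots$ be a basis of spherical harmonics, orthonormal for the normalized surface measure, with degrees $\ell_1\le\ell_2\le\cdots$. Fix $r$. Take a basis $f_1,\dots,f_N$ of the span of the $h_i$ that is orthonormal for $\fint_{\partial B^r}$, and expand $f_i(r\,\cdot)=\sum_ja_{ij}Y_j$ on the unit sphere. The harmonic extension minimizes the Dirichlet integral, so \eqref{eq:Mprime} gives
\[
\frac r2\,\frac d{dr}\log\det M(r)=\frac r{|\partial B^r|}\sum_i\int_{B^r}|\nabla f_i|^2\ge\sum_j\ell_j\sum_ia_{ij}^2.
\]
The weights $\sum_ia_{ij}^2$ lie in $[0,1]$ and add up to $N$. So the right side is at least $\ell_1+\dots+\ell_N$, and
\[
\det M(r)\le r^{2(\ell_1+\dots+\ell_N)}\det M(1).
\]

Comparing with \eqref{eq:lower} we find
\[
\ell_1+\dots+\ell_N\le\sum_i(k_i+\alpha)\le N(k+\alpha).
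\]
So at least $N/2$ of the $\ell_j$ are at most $2(k+\alpha)$. The space of spherical harmonics of degree at most $l$ has dimension at most $C_n(l+1)^{n-1}$. Hence $\binom{k+n}n\le C_n'(k+\alpha+1)^{n-1}$, which is false for large $k$.
\end{proof}

\subsection{Flat systems}
Counting gives no contradiction when $J$ lies in a hyperplane. We use Rolle's theorem instead.

\begin{lemma}\label{lem:flat2}
Let $n=2$. If the system is flat and $J$ is not smooth, then the system is linear.
\end{lemma}

\begin{proof}
Let $F_1,F_2$ be Koenigs charts. By Lemma \ref{lem:flat}(i) we may assume that both map $J\cap B_0$ into $\R$. Work in the chart $F_1$, in a small disc $D$ centered at $0$. There $J$ is nowhere dense in $\R$ and has no isolated points. The map $T=F_2\circ F_1^{-1}$ is real on $J$, hence on $D\cap\R$, and we may assume $T'>0$ there. So $g=(T')^s$ is holomorphic in $D$ and equals $|T'|^s$ on $D\cap\R$.

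By \eqref{eq:koenigs} there are non-negative solutions $u$ and $h$ in $D$ with densities $1$ and $g$. We may take them even in $y=\operatorname{Im}z$. Since $D\setminus J$ is connected, $u>0$ there. The distribution $a=\partial h-g\,\partial u$ satisfies $4\bar\partial a=g\sigma-g\sigma=0$, so it is holomorphic. Let $v=h-gu$. Then $\partial v=a-g'u$ is locally H\"older continuous, so $v\in C^1(D)$.

On $(D\cap\R)\setminus J$ we have $u_y=h_y=0$, and therefore
\[
v_x=2a-g'u.
\]
By continuity this holds on all of $D\cap\R$. On $J$ we have $u=v=0$, and also $v_x=0$ because $J$ has no isolated points. So $a=0$ on $J$, and $a\equiv0$.

Now $v$ is real on $\R$ and vanishes at both ends of each gap of $J$. By Rolle's theorem $g'$ has a zero in each gap. The gaps accumulate at $0$, so $g$ is constant and $T$ is affine. Thus any two Koenigs charts differ by a similarity.
\end{proof}

\begin{lemma}\label{lem:flatn}
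Let $n\ge3$, let $J$ be self-conformal, and let $s<n-1$. If the system is flat, then it is linear.
\end{lemma}

\begin{proof}
Suppose it is flat and not linear. Put $d=n-1$, so that $\alpha=s-d+1\in(0,1)$. Work in a Koenigs chart that contains $\overline{B^1}$ and in which $J\subset\R^d$. Let
\[
E=\bigcup_m\Lambda^{-m}(J\cap B^1),\qquad\sigma=\HH^s|_E.
\]
Then $E\subset\R^d$ is closed, $\Lambda E=E$, $E\cap B^1=J\cap B^1$, and $\sigma(B(x,r))\lesssim r^s$ for all balls. The map $\Lambda$ preserves $\R^d$. We shall prove that $E$ is convex. This is a contradiction, because $s$ is not an integer.

\smallskip\noindent\textbf{Step 1.} \emph{For each homogeneous polynomial $P$ of degree $l$ on $\R^d$ there is $h_P\in C(\R^n)$ with $h_P=0$ on $E$, $\Delta h_P=P\sigma$, and $|h_P(x)|\lesssim|x|^{l+\alpha}$.}

By Lemma \ref{lem:jetsn} there is a solution $h$ near $\overline{B^1}$, even in $x_n$, with density $P+O(|x|^{l+1})$. Let $A_m=\sup_{B^1}|h\circ\Lambda^m|$. Subtracting the Newtonian potential of its Laplacian in $B^1$, we write
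\[
h\circ\Lambda^m=H+O(\rho^{m(l+\alpha)})\quad\text{in }B^1,
\]
with $H$ even and harmonic. In particular $H=O(\rho^{m(l+\alpha)})$ on $E\cap B^1$. By Lemma \ref{lem:flat}(ii) and normal families, for every $\epsilon>0$ all even harmonic functions satisfy
\[
\sup_{B^\rho}|H|\le\epsilon\sup_{B^1}|H|+C_\epsilon\sup_{E\cap B^1}|H|.
\]
With $\epsilon=\frac12\rho^{l+\alpha}$ we get $A_{m+1}\le\epsilon A_m+C\rho^{m(l+\alpha)}$, hence $A_m\lesssim\rho^{m(l+\alpha)}$. So the functions $\rho^{-m(l+\alpha)}h\circ\Lambda^m$ are bounded by $C|x|^{l+\alpha}$. Their densities are locally bounded, so they are locally equicontinuous. A limit along $O^m\to I$ is the required $h_P$.

\smallskip\noindent\textbf{Step 2.} \emph{Cancellation.}
Call $K$ a \emph{kernel} if it is smooth on $\R^d\setminus\{0\}$, even, and homogeneous of degree $1-d$. Define
\[
v_K(x)=\int\big[K(y)-K(x-y)\big]\,d\sigma(y),\qquad x\in\R^d.
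\]
Since $d-1<s<d$, the integral converges absolutely, and $|v_K(x)-v_K(x')|\lesssim\|K\|_{C^1(S^{d-1})}|x-x'|^\alpha$. We claim that if $\kappa$ is smooth on $\R^d\setminus\{0\}$, odd, and homogeneous of degree $2-d$, then for all $x,x'\in E$
\begin{equation}\label{eq:cancel}
v_{\nabla\kappa}(x)=0,\qquad\int_0^1v_{(x'-x)\cdot\nabla\kappa}\big(x+\tau(x'-x)\big)\,d\tau=0.
\end{equation}

Odd spherical harmonics span a dense subspace of the odd functions in $C^2(S^{d-1})$. The harmonics of degree $l$ are spanned by the powers $(\zeta\cdot x)^l$ with $\zeta\in\C^d$ and $\zeta\cdot\zeta=0$. So it suffices to treat
\[
\kappa=(\zeta\cdot\nabla)^{j-1}\big[(\zeta\cdot x)^j|x|^{1-d}\big]=c_j\,(\zeta\cdot x)^{2j-1}|x|^{3-d-2j},\qquad j\ge1,\quad c_j\ne0.
\]
Let $\sigma_R=\sigma|_{B^R}$. By Step 1 there are complex-valued functions $h_l$, vanishing on $E$, such that for every $R$
\[
h_l=|x|^{2-n}*\big((-\zeta\cdot y)^l\sigma_R\big)+H_{l,R}\quad\text{in }B^R,
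\]
with $H_{l,R}$ harmonic and $|H_{l,R}|\lesssim R^{l+\alpha}$. On $\R^d$ put $w=\sum_l\binom jl(\zeta\cdot x)^{j-l}h_l$. By the binomial formula and interior estimates,
\[
w=\big[(\zeta\cdot x)^j|x|^{1-d}\big]*\sigma_R+e_R,\qquad|\nabla^{j+1}e_R|\lesssim R^{\alpha-1}\quad\text{in }B^{R/2}\cap\R^d.
\]
Thus $w\in C^j(\R^d)$. It vanishes on $E$, and by Lemma \ref{lem:flat}(ii) so do its derivatives up to order $j$. Hence $W=(\zeta\cdot\nabla)^{j-1}w$ and $\nabla W$ vanish on $E$. Letting $R\to\infty$ in the resulting formula for $\nabla W(x)-\nabla W(0)$ gives $\nabla W=-v_{\nabla\kappa}$. This proves \eqref{eq:cancel}.

Every kernel satisfies $K=\sum_i\partial_i(x_iK)$. Therefore $v_K=0$ on $E$ for every kernel $K$.

\smallskip\noindent\textbf{Step 3.} \emph{Positivity: if $K\ge0$, then $v_K\ge0$.}
First let $K(x)=|Ax|^{1-d}$, with $A$ an invertible linear map of $\R^d$. Consider
\[
U(X)=\int\big[|Ay|^{2-n}-|X-Ay|^{2-n}\big]\,d\sigma(y),\qquad X\in\R^n.
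\]
This function is continuous, subharmonic, non-constant, and harmonic off $A(E)$, and $|U(X)|\lesssim|X|^\alpha$. Since $U(Ax)=v_K(x)$, it vanishes on $A(E)$. So $U^+$ and $U^-$ are both subharmonic. By the Alt--Caffarelli--Friedman formula \cite{ACF}, the quantity
\[
r^{-4}\int_{B^r}\frac{|\nabla U^+|^2}{|X|^{n-2}}\int_{B^r}\frac{|\nabla U^-|^2}{|X|^{n-2}}
\]
is non-decreasing in $r$. By Caccioppoli's inequality on dyadic balls it is $O(r^{4\alpha-4})$, which tends to $0$ at infinity. So one of $U^\pm$ vanishes identically. If $U^+\equiv0$, then $U$ has a maximum at $0$, which is impossible. Thus $U\ge0$. Moreover $U>0$ on the connected set $\R^n\setminus A(E)$. Taking $A=I$, we record that
\begin{equation}\label{eq:strict}
v_{|x|^{1-d}}>0\quad\text{on }\R^d\setminus E.
\end{equation}

For $\theta\in S^{d-1}$ and $0<\epsilon\le1$, the kernel
\[
K_{\epsilon,\theta}(x)=\big(\epsilon^2(x\cdot\theta)^2+|x-(x\cdot\theta)\theta|^2\big)^{\frac{1-d}2}
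\]
is of the form just treated. As $\epsilon\to0$, its integral $I_\epsilon$ over $S^{d-1}$ diverges logarithmically, while on the sphere it stays bounded away from $\pm\theta$. So $K_{\epsilon,\theta}/I_\epsilon$ is a rotation-invariant approximate identity for even functions on the sphere. For any kernel $K$ it follows that $I_\epsilon^{-1}\int K(\theta)K_{\epsilon,\theta}\,d\theta\to K$ in $C^1(S^{d-1})$. This proves the positivity.

\smallskip\noindent\textbf{Step 4.} \emph{Convexity.}
Take two points of $E$. Since every $v_K$ vanishes on $E$, any point of $E$ can serve as the origin in the definition of $v_K$. So we may assume that the two points are $0$ and $Le_1$ with $L>0$. Write $y=(y_1,\bar y)$ and
\[
D_\epsilon=(\epsilon^2y_1^2+|\bar y|^2)^{1/2},\qquad K_\epsilon=D_\epsilon^{1-d},\qquad K_*=|\bar y|^2|y|^{-1-d}.
\]
We first show that, with a constant depending on $L$,
\begin{equation}\label{eq:tube}
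v_{K_\epsilon}(\tau e_1)\lesssim\epsilon^{s-d},\qquad0\le\tau\le L.
\end{equation}
We have $|D_\epsilon(y-\tau e_1)-D_\epsilon(y)|\le\epsilon L\le LD_\epsilon(y)/|y|$. So the integrand defining $v_{K_\epsilon}(\tau e_1)$ is at most $C\min(1,L/|y|)K_\epsilon(y)$. For $0<b\le1$, the set $\{|y|\le R,\ D_\epsilon\le bR\}$ is covered by $C/b$ balls of radius $bR$, so it has measure at most $Cb^{s-1}R^s$. Also $D_\epsilon\ge\epsilon|y|$. Summing over dyadic $b\gtrsim\epsilon$ gives
\[
\int_{R/2<|y|\le R}K_\epsilon\,d\sigma\lesssim\epsilon^{s-d}R^\alpha.
\]
Summing over dyadic $R$ proves \eqref{eq:tube}.

Now apply \eqref{eq:cancel} to $\kappa=y_1|y|^{-1}D_\epsilon^{2-d}$. Since $\epsilon|y_1|\le D_\epsilon\le|y|$,
\[
\partial_1\kappa=\frac{|\bar y|^2}{|y|^3}D_\epsilon^{2-d}-(d-2)\frac{\epsilon^2y_1^2}{|y|}D_\epsilon^{-d}\ge K_*-(d-2)\,\epsilon K_\epsilon.
\]
Step 3, \eqref{eq:cancel} and \eqref{eq:tube} give
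\[
0\le\int_0^Lv_{K_*}(\tau e_1)\,d\tau\lesssim\epsilon^{1+s-d}=\epsilon^\alpha.
\]
Letting $\epsilon\to0$, we see that the continuous non-negative function $v_{K_*}$ vanishes on the segment $[0,Le_1]$.

Finally, $|y|^{1-d}\le\epsilon^{-2}K_*+(2\epsilon)^{d-1}K_\epsilon$, as one sees by treating $|\bar y|\ge\epsilon|y|$ and $|\bar y|<\epsilon|y|$ separately. By Step 3 and \eqref{eq:tube}, $v_{|x|^{1-d}}\lesssim\epsilon^{s-1}$ on the segment. Since $s>n-2\ge1$, this function vanishes there. By \eqref{eq:strict} the segment lies in $E$.
\end{proof}

\section{Proof of the Main Theorem}

If $J$ is an analytic hypersurface in some ball, the harmonic measure of an adjacent component has a positive density there. So (c) implies (a). If $\dim\omega_\Omega<s$, then $\omega_\Omega$ is carried by an $\HH^s$-null set. So (a) implies (b).

Assume (b), and suppose that $J$ is not smooth. By Theorem \ref{thm:blow} there is a good chart, so the results of the previous section apply. Lemma \ref{lem:large} gives $s<n-1$. By Lemma \ref{lem:linear} the system is not linear. By Lemmas \ref{lem:flat2} and \ref{lem:flatn} it is then not flat. Lemmas \ref{lem:jets2} and \ref{lem:jetsn} now provide, for every $k$, a Koenigs chart in which $\cV$ has all $k$-jets. This contradicts Lemma \ref{lem:count}. Hence (b) implies (c), and Corollary \ref{cor} follows at once.\qed

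\begin{proof}[Proof of Theorem \ref{thm:rat}]
Put the attracting fixed point at $\infty$, so that $J\subset\C$. We use four known facts.
\begin{enumerate}[label=(F\arabic*)]
\item Let $s$ be the supremum of the dimensions of ergodic invariant measures of positive entropy. Then $0<s\le\dim J$, and there is a finite measure $\sigma$ with support $J$ such that $\sigma(f(A))=\int_A|f'|^sd\sigma$ whenever $f$ is injective on $A$ \cite[Chapter 12]{PU}.
\item An ergodic invariant measure of positive entropy has positive Lyapunov exponent. For almost every $x$ there are $r>0$ and $n_j\to\infty$ such that $f^{n_j}$ has a univalent inverse branch $\phi_j$ on $B(f^{n_j}(x),r)$ sending the center to $x$, with the diameters of the images tending to zero \cite[Chapter 11]{PU}.
\item If such a measure has dimension $s$, it is absolutely continuous with respect to $\sigma$ \cite{Le,Do}.
\item A smooth Julia set is a circle or an arc of a circle \cite{Fa}; see also \cite{EvS}.
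\end{enumerate}

Let $\Omega$ be the immediate basin, $\omega=\omega^\infty_\Omega$, and $\cG$ the Green function, extended by zero. The map $f:\Omega\to\Omega$ is proper, of degree at least two, and $f_*\omega^z=\omega^{f(z)}$. So $\omega$ is invariant. It is ergodic: if $f^{-1}(A)=A$, then $z\mapsto\omega^z(A)$ is $f$-invariant, hence constant, hence $0$ or $1$.

The function $\cG\circ f$ is the sum of the Green functions with poles at the preimages of $\infty$, counted with multiplicity. At least two of these poles lie in $\Omega$, and one is $\infty$. By Harnack's inequality there is $c>0$ such that $\omega(f(A))\ge(1+c)\,\omega(A)$ whenever $f$ is injective on $A$. The entropy is at least the integral of the logarithm of the Jacobian, so it is positive.

By (F1), $\dim\omega\le s\le\dim J$. Suppose that $\dim\omega=s$. By (F3), $\omega=g\sigma$ with $g\in L^1(\sigma)$. Choose $x$ as in (F2) that is a Lebesgue point of $g$ for $\sigma$, with $g(x)>0$, and that is not in the countable forward orbit of the critical points. Pass to a subsequence with $f^{n_j}(x)\to x_0\in J$. Let $B_0$ be a disc centered at $x_0$, so small that the $\phi_j$ are defined on $100B_0$ for large $j$.

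Let $\cS$ consist of the univalent inverse branches $\phi$ of iterates of $f$ on $B_0$ with $\phi(B_0)\Subset B_0$. Then (S1) holds. Every disc $B\subset B_0$ centered on $J$ contains an iterated preimage of $x$. The corresponding local inverse branch at $x$, composed with $\phi_j$ for large $j$, maps $B_0$ compactly into $B$. So (S2) holds, and we have a conformal system.

Put $r_j=|\phi_j'(x_0)|$. By Koebe's theorems, $\phi_j(B_0)\subset B(x,3r_j)\subset\phi_j(50B_0)$ for large $j$, so $\sigma(B(x,3r_j))\lesssim r_j^s$. We may assume that $F_j=(\phi_j-x)/r_j$ converges to a chart $F$. The functions $u_j=\cG\circ\phi_j/(g(x)r_j^s)$ satisfy
\[
\big\|\Delta u_j-|F_j'|^s\sigma\big\|_{\rm TV}\lesssim\fint_{B(x,3r_j)}\Big|\frac g{g(x)}-1\Big|\,d\sigma\to0.
\]
By Lemma \ref{lem:compact}, $F$ is good. By (F4), $J$ is not smooth. Lemmas \ref{lem:jets2}, \ref{lem:count} and \ref{lem:flat2} then show that the system is linear.

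Take a Koenigs chart in which all elements of $\cS$ are affine. Its functional equation extends its inverse to a meromorphic function $\Psi$ on $\C$, the Poincar\'e function. If the affine map $S$ represents a branch of $f^{-k}$ in $\cS$, then $f^k\circ\Psi\circ S=\Psi$ near $0$, hence everywhere. So the closed set $E=\Psi^{-1}(J)$ satisfies $S(E)=E$. By Lemma \ref{lem:group}, near one of its points $J$ coincides in the chart with a point, a line, or the plane. But $J$ has no isolated points, is not smooth, and has empty interior. This contradiction gives $\dim\omega<s\le\dim J$.
\end{proof}

\begin{thebibliography}{HMMTZ}

\bibitem[ACF]{ACF} H.~W. Alt, L.~Caffarelli, A.~Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984).

\bibitem[Az]{Az} J.~Azzam, \emph{Dimension drop for harmonic measure on Ahlfors regular boundaries}, Potential Anal. 53 (2020).

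\bibitem[AH+1]{7au} J.~Azzam, S.~Hofmann, J.~M. Martell, S.~Mayboroda, M.~Mourgoglou, X.~Tolsa, A.~Volberg, \emph{Rectifiability of harmonic measure}, Geom. Funct. Anal. 26 (2016).

\bibitem[AH+2]{AHMMT} J.~Azzam, S.~Hofmann, J.~M. Martell, M.~Mourgoglou, X.~Tolsa, \emph{Harmonic measure and quantitative connectivity}, Invent. Math. 222 (2020).

\bibitem[BJ]{BJ} M.~Badger, R.~Jain, \emph{Universal dimension drop for harmonic measure}, arXiv:2612.15393.

\bibitem[Ba]{Ba} A.~Batakis, \emph{Harmonic measure of some Cantor type sets}, Ann. Acad. Sci. Fenn. Math. 21 (1996).

\bibitem[Bo]{Bo} J.~Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987).

\bibitem[CJT]{CJT} Y.~Cai, C.~Jeznach, X.~Tolsa, \emph{Failure of dimension drop for harmonic measure on Ahlfors regular flat boundaries}, arXiv:2610.15805.

\bibitem[Ca]{Ca} L.~Carleson, \emph{On the support of harmonic measure for sets of Cantor type}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985).

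\bibitem[CM]{CM} T.~Colding, W.~Minicozzi, \emph{Harmonic functions on manifolds}, Ann. of Math. 146 (1997).

\bibitem[DJJ]{DJJ} G.~David, C.~Jeznach, A.~Julia, \emph{Cantor sets with absolutely continuous harmonic measure}, J. \'Ec. polytech. Math. 10 (2023).

\bibitem[DM]{DMa} G.~David, P.~Mattila, \emph{Removable sets for Lipschitz harmonic functions in the plane}, Rev. Mat. Iberoam. 16 (2000).

\bibitem[DS]{DS} G.~David, S.~Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem[Do]{Do} N.~Dobbs, \emph{Measures with positive Lyapunov exponent and conformal measures in rational dynamics}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem[EvS]{EvS} A.~Eremenko, S.~van Strien, \emph{Rational maps with real multipliers}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[Fa]{Fa} P.~Fatou, \emph{Sur les \'equations fonctionnelles}, Bull. Soc. Math. France 48 (1920).

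\bibitem[HKM]{HKM} J.~Heinonen, T.~Kilpel\"ainen, O.~Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford Univ. Press, 1993.

\bibitem[HMMTZ]{HMMTZ} S.~Hofmann, J.~M. Martell, S.~Mayboroda, T.~Toro, Z.~Zhao, \emph{Uniform rectifiability and elliptic operators satisfying a Carleson measure condition}, Geom. Funct. Anal. 31 (2021); see also the preprint \emph{Part I: The small constant case}.

\bibitem[JW]{JW} P.~Jones, T.~Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. 161 (1988).

\bibitem[Le]{Le} F.~Ledrappier, \emph{Quelques propri\'et\'es ergodiques des applications rationnelles}, C. R. Acad. Sci. Paris S\'er. I 299 (1984).

\bibitem[Li]{Li} P.~Li, \emph{Harmonic sections of polynomial growth}, Math. Res. Lett. 4 (1997).

\bibitem[MV]{MV} N.~Makarov, A.~Volberg, \emph{On the harmonic measure of discontinuous fractals}, LOMI preprint, 1986.

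\bibitem[MR]{MR} R.~Ma\~n\'e, L.~F. da Rocha, \emph{Julia sets are uniformly perfect}, Proc. Amer. Math. Soc. 116 (1992).

\bibitem[NTV]{NTV} F.~Nazarov, X.~Tolsa, A.~Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014).

\bibitem[PRSS]{PRSS} Y.~Peres, M.~Rams, K.~Simon, B.~Solomyak, \emph{Equivalence of positive Hausdorff measure and the open set condition for self-conformal sets}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[PU]{PU} F.~Przytycki, M.~Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge Univ. Press, 2010.

\bibitem[PUZ]{PUZ} F.~Przytycki, M.~Urba\'nski, A.~Zdunik, \emph{Harmonic, Gibbs and Hausdorff measures on repellers for holomorphic maps, I}, Ann. of Math. 130 (1989).

\bibitem[To]{To} X.~Tolsa, \emph{The dimension of harmonic measure on some AD-regular flat sets of fractional dimension}, Int. Math. Res. Not. (2024).

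\bibitem[UZ]{UZ} M.~Urba\'nski, A.~Zdunik, \emph{Hausdorff dimension of harmonic measure for self-conformal sets}, Adv. Math. 171 (2002).

\bibitem[V1]{V1} A.~Volberg, \emph{On the dimension of harmonic measure of Cantor repellers}, Michigan Math. J. 40 (1993).

\bibitem[V2]{V2} A.~Volberg, \emph{One phase problem for two positive harmonic functions: below the codimension 1 threshold}, preprint, 2022.

\bibitem[Zd]{Zd} A.~Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. 99 (1990).

\end{thebibliography}

\end{document}
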